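\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sq}{\subseteq}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
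\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{The isomorphism problem for rings of differential operators\\ in positive characteristic and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a normal $F$-finite domain $R$ of characteristic $p>0$, we determine all $F$-finite rings $S$ whose ring of differential operators $D_S$ is isomorphic, or Morita equivalent, to $D_R$. We also give a necessary and sufficient condition for $D_R$ to be isomorphic to its opposite ring. As applications, the abstract ring $D_R$ detects the Pontryagin classes of a smooth variety and the Reidemeister torsion of a tame isolated quotient singularity. Finally, we prove that a normal complex affine variety is determined by the Morita class of its ring of differential operators over a finitely generated ring of definition.
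\end{abstract}

\section{Introduction}

Let $R$ be a commutative algebra over a ring $k$, and let $D_{R|k}$ be Grothendieck's ring of $k$-linear differential operators on $R$ \cite[\S16]{EGA}. With its order filtration this ring determines $R$. Without the filtration, two basic questions arise. When is $D_{R|k}$ isomorphic to $D_{S|k}$? When is $D_{R|k}$ isomorphic to $D_{R|k}^{op}$?

The first question goes back to Stafford and to Smith, and it has been studied mostly over $\C$. For curves it is settled by work of Makar-Limanov, Perkins, Letzter, Kouakou, Berest and Wilson; see the survey \cite{BW}. Much less is known in higher dimension. Levasseur, Smith and Stafford found non-isomorphic singular varieties with isomorphic rings of differential operators \cite{LSS}. Tikaradze proved that smooth affine varieties with Morita equivalent rings of differential operators have isomorphic cotangent bundles \cite{Tik}. Ben-Zvi and Nevins showed that certain homeomorphisms, the cuspidal quotients, induce Morita equivalences \cite{BZN}.

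The second question was posed for singular varieties by Bavula, in the context of characteristic zero \cite[Question 2]{Bav}. Yekutieli \cite{Yek98} and Quinlan-Gallego \cite{QG} gave sufficient conditions. In particular, it is shown in \cite{QG} that $D_{R|k}$ has an anti-automorphism fixing $R$ for large classes of local or graded Gorenstein rings in all characteristics, and for invariants of finite groups without pseudoreflections in characteristic zero.

In this paper we answer both questions for normal domains of characteristic $p>0$, in every dimension. We make no assumption on the isomorphisms: they need not respect any filtration, nor the subring of functions. We then use the same idea to answer the first question, up to isomorphism over $\C$, when the base is $\Z$ or any other finitely generated subring of $\C$.

We now describe the results. Section \ref{s-back} fixes terminology. Briefly, an injective homomorphism $\sigma:R\to S$ is \emph{purely inseparable} if its image contains $S^{p^n}$ for some $n$. A Weil divisor $E$ is \emph{divisible} if its class has a compatible system of $p^n$-th roots; when the class group is finitely generated, this means that the class has finite order prime to $p$. We write $M(E)$ for the reflexive twist of $M$ by $E$, and $\add M$ for the class of direct summands of the modules $M^n$. Our main result is proved in Section \ref{s-class}.

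\begin{theorem*}[\ref{t-iso} and \ref{t-morita}]
Let $R$ be a normal $F$-finite domain and $S$ be any $F$-finite ring, both of characteristic $p$. Then $D_S\cong D_R$ if and only if there are a purely inseparable homomorphism $\sigma:R\to S$, an integer $e\geq0$ and a divisible divisor $E$ with
$$\sigma_*S\cong (F^e_*R)(E)$$
as $R$-modules. The rings $D_S$ and $D_R$ are Morita equivalent if and only if there are such $\sigma,e,E$ with $\add\sigma_*S=\add\,(F^e_*R)(E)$.
\end{theorem*}

For example, a domain $S$ has the same ring of differential operators as a polynomial ring over a perfect field exactly when it is a Cohen--Macaulay purely inseparable extension of that polynomial ring (Corollary \ref{c-regular}).

Section \ref{s-sym} deals with opposite rings. Here $\omega$ is the canonical module (see Setup \ref{setup-omega}).

\begin{theorem*}[\ref{t-sym}]
Let $R$ be a normal $F$-finite domain.
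\begin{enumerate}[(1)]
\item The ring $D_R$ has an anti-automorphism that fixes $R$ if and only if the class of $\omega$ is divisible.
\item We have $D_R\cong D_R^{op}$ if and only if $\sigma_*R\cong(F^e_*\omega)(E)$ for some purely inseparable endomorphism $\sigma$ of $R$, some $e\geq 0$ and some divisible divisor $E$.
\end{enumerate}
\end{theorem*}

The two conditions differ (Example \ref{e-segre}), and both can fail. For singular generic determinantal rings in characteristic $p$ we show that $D_R\cong D_R^{op}$ holds exactly for square matrices (Theorem \ref{t-det}). Over $\C$ it holds for matrices of every shape.

In Section \ref{s-inv} we make the main theorem explicit in two cases, and the answers resemble classical results of differential topology. For smooth varieties, an isomorphism of rings of differential operators preserves the rational Pontryagin classes (Theorem \ref{t-smooth}). For quotient singularities we obtain the following.

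\begin{theorem*}[\ref{t-quot} and \ref{c-lens}]
Let $k$ be algebraically closed of characteristic $p$. Let $G$ and $H$ be finite groups of order prime to $p$, acting linearly on $V$ and $W$, and freely away from the origin. Assume that $V$ and $W$ have dimension at least two. If $k[[V]]^G$ and $k[[W]]^H$ have isomorphic $k$-algebras of differential operators, then there is an isomorphism $G\cong H$ under which $V\oplus V^*\cong W\oplus W^*$. For cyclic groups of order $n\geq 3$, the associated oriented lens spaces are diffeomorphic; this condition is also sufficient if $-1$ is a power of $p$ modulo $n$.
\end{theorem*}

Section \ref{s-int} returns to characteristic zero.

\begin{theorem*}[\ref{t-int}]
Let $\Lambda\sq\C$ be a finitely generated ring. Let $R$ and $S$ be finitely generated $\Lambda$-algebras such that $R\otimes_\Lambda\C$ and $S\otimes_\Lambda\C$ are normal domains. If $D_{R|\Lambda}$ and $D_{S|\Lambda}$ are Morita equivalent over $\Lambda$, then $R\otimes_\Lambda\C\cong S\otimes_\Lambda\C$ as $\C$-algebras.
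\end{theorem*}

This does not settle the isomorphism problem over $\C$ itself, since an isomorphism over $\C$ need not be defined over any $\Lambda$ (Remark \ref{r-fourier}).

The idea behind all of these results is that, although $R$ cannot be recognized inside $D_R$, its subrings $R^{p^e}$ can be recognized up to cofinality, as centralizers of finite sets. This is in the spirit of Makar-Limanov's use of ad-nilpotent elements for curves \cite[\S4]{BW}. We then apply the Skolem--Noether theorem one level at a time, a device used in \cite[\S4]{QG} for anti-automorphisms that fix the functions.

\section{Background}\label{s-back}

Until Section \ref{s-int}, all rings have characteristic $p>0$, and $q,q'$ denote powers of $p$.

\subsection{Differential operators in positive characteristic}

A commutative ring $A$ is $F$-finite if it is Noetherian and module-finite over $A^p$. For a finitely generated module $M$ over such a ring we put
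$$D_A(M):=\bigcup_q\End_{A^q}(M),\qquad D_A:=D_A(A).$$
Then $D_A=D_{A|k}$ for every perfect subfield $k\sq A$ \cite[\S2.5]{SVdB}. Note that $\End_{A^q}(M)$ is the centralizer of $A^q$ in $D_A(M)$.

We write $\sigma_*$ for restriction of scalars along a homomorphism $\sigma$, and $F$ for the Frobenius. If $A\sq S$ is a purely inseparable extension of $F$-finite rings, then $S$ is module-finite over $A$, and the chains $(A^q)_q$ and $(S^q)_q$ are cofinal in each other. Hence
\begin{equation}\label{eq-cofinal}
D_S(N)=D_A(N)
\end{equation}
for every finitely generated $S$-module $N$.

Recall that a ring is Morita equivalent to a ring $D$ if and only if it is isomorphic to $\eps M_n(D)\eps$ for a full idempotent $\eps$, that is, one which generates $M_n(D)$ as a two-sided ideal.

\subsection{Reflexive modules and divisors}

Let $A$ be a normal $F$-finite domain with fraction field $K$. Reflexive modules are always assumed to be finitely generated. Such a module $M$ is the intersection, inside $M_K:=M\otimes_AK$, of its localizations at the height one primes $\fp$. In particular, $M$ is also reflexive over $A^q$. Let $\pi_\fp$ be a uniformizer of $A_\fp$. For a Weil divisor $E=\sum E_\fp[\fp]$ we set
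$$M(E):=\bigcap_\fp\pi_\fp^{-E_\fp}M_\fp .$$
Thus $fM=M(-\dv f)$ for $f\in K^\times$. If $M\neq0$, the submodule $M(E)\sq M_K$ determines $E$.

\begin{definition}
A class $c\in\Cl(A)$ is \emph{divisible} if there are classes $c_0=c,c_1,c_2,\dots$ with $pc_{e+1}=c_e$ for all $e$. A divisor or line bundle is divisible if its class is.
\end{definition}

The divisible classes form a subgroup $\Cl(A)_{\rm div}$. It contains the torsion of order prime to $p$, and equals it when $\Cl(A)$ is finitely generated.

The following is a form of a standard fact about maximal orders.

\begin{lemma}\label{l-order}
Let $M$ and $N$ be nonzero reflexive $A$-modules with $M_K=N_K$. Then $\End_{A^q}(M)=\End_{A^q}(N)$ inside $\End_{K^q}(M_K)$ if and only if $N=M(qE)$ for some divisor $E$.
\end{lemma}
\begin{proof}
Each of the two rings is the intersection of its localizations at height one primes, and $M_\fp=N_\fp$ for almost all $\fp$. We may therefore assume that $A$ is a discrete valuation ring with uniformizer $\pi$. Then $A^q$ is a discrete valuation ring with uniformizer $\pi^q$, and $\End_{A^q}(M)$ is a full matrix ring over it. The $A^q$-lattices stable under this matrix ring are the $\pi^{qj}M$ with $j\in\Z$, and they all have the same endomorphism ring.
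\end{proof}

\section{Isomorphisms and Morita equivalences}\label{s-class}

\subsection{Isomorphisms that fix the functions}

We first treat isomorphisms that are the identity on $A$. For line bundles on smooth varieties, the divisible classes below are familiar from the theory of stratified bundles \cite{Gie}; see also \cite{Mun} for twisted differential operators in that setting.

\begin{proposition}\label{p-fix}
Let $A$ be a normal $F$-finite domain and let $M,N$ be nonzero reflexive $A$-modules. There is a ring isomorphism $D_A(M)\to D_A(N)$ that fixes $A$ if and only if $N\cong M(E)$ for some divisible divisor $E$.
\end{proposition}
\begin{proof}
Let $\Phi$ be such an isomorphism and let $q=p^e$. Taking centralizers of $A^q$, we see that $\Phi$ restricts to an $A^q$-algebra isomorphism $\End_{A^q}(M)\to\End_{A^q}(N)$. We tensor with $K^q$ and apply the Skolem--Noether theorem. This gives a $K^q$-linear bijection $u_e:M_K\to N_K$ such that
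$$\Phi(\xi)=u_e\xi u_e^{-1}\qquad\text{for all }\xi\in\End_{A^q}(M).$$
We identify $M_K$ with $N_K$ by means of the $K$-linear map $u_0$. Then $u_e$ commutes with $\End_A(M)$, which contains $A$. So $u_e$ is $K$-linear and central in $\End_K(M_K)$; that is, it is multiplication by some $f_e\in K^\times$, and $f_0=1$. Moreover $f_{e+1}/f_e$ commutes with $\End_{A^q}(M)$, so that
\begin{equation}\label{eq-f}
f_{e+1}=f_e\,g_e^{p^e}\qquad\text{for some }g_e\in K^\times.
\end{equation}
We have $\End_{A^q}(N)=\End_{A^q}(f_eM)$. By Lemma \ref{l-order} there are divisors $E_e$ with
\begin{equation}\label{eq-E}
N=(f_eM)(p^eE_e)=M(p^eE_e-\dv f_e).
\end{equation}
The divisor $p^eE_e-\dv f_e$ is therefore independent of $e$. The group of divisors is torsion-free, so \eqref{eq-f} gives $pE_{e+1}-E_e=\dv g_e$. Hence $N=M(E_0)$, and $E_0$ is divisible.

Conversely, let $N=M(E_0)$, and choose $E_e$ and $g_e$ with $pE_{e+1}-E_e=\dv g_e$. Put $f_0=1$ and define $f_e$ by \eqref{eq-f}. Then \eqref{eq-E} holds. By Lemma \ref{l-order}, conjugation by $f_e$ is an isomorphism $\End_{A^{p^e}}(M)\to\End_{A^{p^e}}(N)$. These isomorphisms fix $A$, and they are compatible by \eqref{eq-f}. Their union is the required isomorphism.
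\end{proof}

\subsection{Arbitrary isomorphisms}

The next lemma lets us locate functions inside the abstract ring.

\begin{lemma}\label{l-cent}
\begin{enumerate}[(a)]
\item Every $F$-finite ring $S$ is the centralizer of a finite subset of $D_S$.
\item Let $R$ be a normal $F$-finite domain and $M$ be a nonzero reflexive $R$-module. For every $q$, the ring $R^q$ is the centralizer of a finite subset of $D_R(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y_1,\dots,y_n$ generate $S$ as an $S^p$-algebra. By induction they generate $S$ over every $S^q$. An element of $D_S$ is linear over some $S^q$, so if it commutes with the $y_i$ then it is $S$-linear. This proves (a).

For (b), let $\Sigma$ consist of finitely many generators of the $R^p$-algebra $R$, together with finitely many generators of the $R^q$-module $\End_{R^q}(M)$. Clearly $R^q$ centralizes $\Sigma$. If $\xi$ centralizes $\Sigma$, then it is $R$-linear by the argument for (a). It therefore lies in the center of $\End_{R^q}(M)$. This center consists of the elements of the fraction field of $R^q$ that preserve $M$. Such elements are integral over $R^q$, and so they lie in $R^q$ by normality.
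\end{proof}

We prove the main theorem for an arbitrary reflexive module $M$. The case $M=R$ is the one stated in the introduction.

\begin{theorem}\label{t-iso}
Let $R$ be a normal $F$-finite domain, $M$ be a nonzero reflexive $R$-module and $S$ be an $F$-finite ring. The following are equivalent:
\begin{enumerate}[(1)]
\item The rings $D_S$ and $D_R(M)$ are isomorphic.
\item For some $q$, the ring $A:=R^q$ has a purely inseparable embedding into $S$ such that $S\cong M(E)$ as $A$-modules, where $E$ is a divisible divisor on $\Spec A$.
\item There are a purely inseparable homomorphism $\sigma:R\to S$, an integer $e\geq0$ and a divisible divisor $E$ on $\Spec R$ such that $\sigma_*S\cong(F^e_*M)(E)$.
\end{enumerate}
If $R$ and $S$ are algebras over a perfect field $k$, then the isomorphism in (1) can be chosen $k$-linear if and only if the embedding in (2) can.
\end{theorem}
\begin{proof}
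Conditions (2) and (3) correspond under the isomorphism $F^e:R\to R^{p^e}$. If (2) holds, then \eqref{eq-cofinal} and Proposition \ref{p-fix} give an isomorphism
$$D_S=D_A(S)\cong D_A(M)=D_R(M)$$
that fixes $A$.

Now let $\Phi:D_R(M)\to D_S$ be any ring isomorphism. By Lemma \ref{l-cent}(a), $S$ is the centralizer of a finite set $\Sigma$. Choose $q$ such that all elements of $\Phi^{-1}(\Sigma)$ are $R^q$-linear, and put $A:=R^q$. Then $\Phi(A)$ centralizes $\Sigma$, so $\Phi(A)\sq S$.

By Lemma \ref{l-cent}(b), $A$ is the centralizer of a finite set $\Sigma'$. The elements of $\Phi(\Sigma')$ are $S^{q'}$-linear for some $q'$, so $S^{q'}\sq\Phi(A)$. Thus $\Phi$ restricts to a purely inseparable embedding $A\to S$, which we regard as an inclusion. By \eqref{eq-cofinal}, $\Phi$ is now an isomorphism $D_A(M)\to D_A(S)$ that fixes $A$.

Taking centralizers of $A$ gives an $A$-linear isomorphism $\End_A(M)\cong\End_A(S)$. Hence $\End_A(S)$ is reflexive. The inclusion $S\sq\End_A(S)$ is split by $\xi\mapsto\xi(1)$, so $S$ is a reflexive $A$-module as well. Proposition \ref{p-fix} now yields (2).

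The last assertion holds because $k\sq A$, and in both directions the isomorphism extends the embedding of $A$.
\end{proof}

\begin{theorem}\label{t-morita}
Let $R$ be a normal $F$-finite domain and $S$ be an $F$-finite ring. Then $D_S$ is Morita equivalent to $D_R$ if and only if
$$\add\sigma_*S=\add\,(F^e_*R)(E)$$
for some purely inseparable $\sigma:R\to S$, some $e\geq 0$ and some divisible divisor $E$.
\end{theorem}
\begin{proof}
Suppose that $D_S\cong\eps M_n(D_R)\eps$, where $\eps$ is idempotent and $1=\sum_i a_i\eps b_i$. Choose $q$ such that $\eps$ and all the $a_i,b_i$ are linear over $B:=R^q$. Then $M:=\eps(R^{\oplus n})$ is a nonzero reflexive $B$-module, and $D_S\cong D_B(M)$. The equation $1=\sum a_i\eps b_i$ exhibits $R^{\oplus n}$ as a summand of a sum of copies of $M$. So $\add M=\add R$ over $B$, and hence over every $B^{q'}$.

By Theorem \ref{t-iso}, some $A=B^{q'}$ has a purely inseparable embedding into $S$ with $S\cong M(E)$ and $E$ divisible. Twisting by $E$ preserves direct sums, so $\add S=\add R(E)$ over $A$. Identifying $A$ with $R$ through Frobenius gives the stated condition.

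Conversely, suppose that $A=R^q$ has a purely inseparable embedding into $S$, and that $\add S=\add N$ over $A$, where $N=R(E)$ and $E$ is divisible. Then $S\cong\eps(N^{\oplus n})$ for an idempotent $\eps\in\End_A(N^{\oplus n})$. This idempotent is full because $N\in\add S$. It remains full in $M_n(D_A(N))$, so $D_S$ is Morita equivalent to $D_A(N)$. Finally, $D_A(N)\cong D_R$ by Proposition \ref{p-fix}.
\end{proof}

For regular rings the answer is particularly simple. The ``if'' part of (a) below is of the type considered in \cite{BZN}.

\begin{corollary}\label{c-regular}
Let $R$ be a regular $F$-finite domain and $S$ be an $F$-finite ring.
\begin{enumerate}[(a)]
\item The ring $D_S$ is Morita equivalent to $D_R$ if and only if $S$ is Cohen--Macaulay and there is a purely inseparable homomorphism $R\to S$.
\item Let $R=k[x_1,\dots,x_d]$, with $k$ perfect and $d\geq1$. Then $D_S\cong D_R$ if and only if $S$ is Cohen--Macaulay and there is a purely inseparable homomorphism $R\to S$ whose rank is a power of $p$. The rank condition is automatic if $S$ is a domain.
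\end{enumerate}
\end{corollary}
\begin{proof}
By Kunz's theorem, $(F^e_*R)(E)$ is projective of positive rank, so $\add\,(F^e_*R)(E)$ consists of all finitely generated projective modules. By the Auslander--Buchsbaum formula, $\sigma_*S$ is projective exactly when $S$ is Cohen--Macaulay. This proves (a).

In (b), the module $F^e_*R$ is free of rank $p^{de}$, which gives necessity. Conversely, $\sigma_*S$ is free by the Quillen--Suslin theorem. After precomposing $\sigma$ with $x_1\mapsto x_1^{p^j}$ for a suitable $j$, its rank has the form $p^{de}$. Now apply Theorem \ref{t-iso}.
\end{proof}

\begin{remark}
One consequence holds without normality. If $R$ and $S$ are any $F$-finite rings and $\Phi:D_R\to D_S$ is an isomorphism, then Lemma \ref{l-cent}(a) gives $\Phi(R^q)\sq S$ and $S^q\sq\Phi(R)$ for large $q$. So $R$ and $S$ are purely inseparable over a common subring, and their perfections are isomorphic.
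\end{remark}

\section{Opposite rings}\label{s-sym}

\subsection{Existence of anti-automorphisms}

For a module-finite endomorphism $\sigma$ of $R$ we put $\sigma^\flat N:=\Hom_R(\sigma_*R,N)$, on which $R$ acts by premultiplication.

\begin{setup}\label{setup-omega}
Let $R$ be a normal $F$-finite domain, and let $\omega$ be a reflexive module of rank one with $F^\flat\omega\cong\omega$. We write $K_R\in\Cl(R)$ for its class. By duality for finite maps, the usual canonical module has this property when $R$ is local or essentially of finite type over a perfect field.
\end{setup}

The following lemma rests on the right $D_R$-module structure on $\omega$ constructed in \cite[\S3]{QG}.

\begin{lemma}\label{l-adj}
There is an anti-isomorphism $D_R\to D_R(\omega)$ that fixes $R$.
\end{lemma}
\begin{proof}
An isomorphism $\omega\cong F^\flat\omega$ has the form $w\mapsto[r\mapsto C(rw)]$ for an $R$-linear map $C:F_*\omega\to\omega$. By adjunction and induction, $w\mapsto[r\mapsto C^e(rw)]$ is an isomorphism $F^e_*\omega\to\Hom_R(F^e_*R,\omega)$. Thus every $\xi\in\End_{R^{p^e}}(R)$ has a unique transpose $\xi^t\in\End_{R^{p^e}}(\omega)$ with
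$$C^e(r\,\xi^t(w))=C^e(\xi(r)\,w)\qquad(r\in R,\ w\in\omega).$$
Transposition is an anti-homomorphism that fixes $R$. It is a map between reflexive $R^{p^e}$-modules, and it is bijective at height one primes, where all the modules involved are free. So it is bijective. Applying $C$ to the displayed identity shows that $\xi^t$ does not depend on $e$.
\end{proof}

\begin{theorem}\label{t-sym}
Let $R$ and $\omega$ be as in Setup \ref{setup-omega}.
\begin{enumerate}[(1)]
\item The ring $D_R$ has an anti-automorphism that fixes $R$ if and only if $K_R$ is divisible.
\item We have $D_R\cong D_R^{op}$ if and only if $\sigma_*R\cong(F^e_*\omega)(E)$ for some purely inseparable endomorphism $\sigma$ of $R$, some $e\geq0$ and some divisible divisor $E$.
\item For $\sigma$ and $e$ as in (2), we have $\sigma^*K_R=-p^eK_R$ in $(\Cl(R)/\Cl(R)_{\rm div})\otimes\Q$.
\end{enumerate}
\end{theorem}
\begin{proof}
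In view of Lemma \ref{l-adj}, part (1) is Proposition \ref{p-fix} for the modules $R$ and $\omega$. Part (2) is Theorem \ref{t-iso} for $S=R$ and $M=\omega$.

For (3), let $r$ be the common rank of $\sigma_*R$ and $F^e_*R$. Since $\sigma$ induces a bijection on height one primes, pullback and pushforward of divisors satisfy $\sigma^*\sigma_*=r$. The same holds for $F^e$, and $(F^e)^*$ is multiplication by $p^e$.

For a reflexive module $M$ of rank $r$, let $c(M)$ be the class of $(\bigwedge^rM)^{**}$. Computing at height one primes, we have for every divisor $T$
$$c(M(T))=c(M)+r[T],\quad c(\Hom_R(M,\omega))=rK_R-c(M),\quad c(\sigma_*(R(T)))=c(\sigma_*R)+\sigma_*[T].$$
Write $\sigma^\flat\omega\cong\omega(T)$. Since $\sigma$ commutes with $F$,
$$\omega(pT)\cong F^\flat\sigma^\flat\omega\cong\sigma^\flat F^\flat\omega\cong\omega(T),$$
so $[T]$ is torsion. From now on we compute in $(\Cl(R)/\Cl(R)_{\rm div})\otimes\Q$. Applying $c$ to the identity $\Hom_R(\sigma_*R,\omega)=\sigma_*\sigma^\flat\omega$ gives
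$$2c(\sigma_*R)=rK_R-\sigma_*K_R.$$
The same formula holds for $F^e$, and hence $2c(F^e_*\omega)=rK_R+F^e_*K_R$. The isomorphism in (2) now yields $\sigma_*K_R=-F^e_*K_R=-rp^{-e}K_R$. Applying $\sigma^*$ finishes the proof.
\end{proof}

When $\Cl(R)$ is finitely generated, the condition in (1) says that $R$ is $\Q$-Gorenstein of index prime to $p$. The condition in (2) is strictly weaker.

\begin{example}\label{e-segre}
Let $k$ be perfect, and let $R=\bigoplus_j k[x_1,x_2]_j\otimes k[y_1,y_2]_{pj}$ be the section ring of $\mathcal O(1,p)$ on $\mathbb P^1\times\mathbb P^1$. Then $\Cl(R)=\Z^2/\Z(1,p)\cong\Z$ and $K_R=(-2,-2)\neq0$. So no anti-automorphism of $D_R$ fixes $R$.

The ring $R$ is purely inseparable over the quadric cone $A:=k[x_iy_j^p]$. Sorting monomials by their $y$-exponents modulo $p$ gives $R\cong A\oplus I^{\oplus(p-1)}$, where $I=Ax_1+Ax_2$. Since $A$ is a hypersurface,
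$$\omega\cong\Hom_A(R,A)\cong A\oplus(I^*)^{\oplus(p-1)},\qquad I^*\cong Ay_1^p+Ay_2^p .$$
The automorphism of $A$ that exchanges $x_i$ and $y_i^p$ therefore exchanges the $A$-modules $R$ and $\omega$. Hence $D_R=D_A(R)\cong D_A(\omega)\cong D_R^{op}$.
\end{example}

\subsection{Determinantal rings}

\begin{theorem}\label{t-det}
Let $k$ be a perfect field of characteristic $p$. Let $R$ be the coordinate ring of the variety $X$ of $m\times n$ matrices of rank at most $t$, where $1\leq t<\min(m,n)$. Then $D_R\cong D_R^{op}$ if and only if $m=n$.
\end{theorem}
\begin{proof}
The ring $R$ is normal, $\Cl(R)\cong\Z$, and $K_R=0$ exactly when $m=n$ \cite[\S7.3]{BH}. If $m=n$ we apply Theorem \ref{t-sym}(1). Suppose that $m\neq n$ and $D_R\cong D_R^{op}$. By Theorem \ref{t-sym}(3), some purely inseparable endomorphism $\sigma$ acts on $\Cl(R)$ as multiplication by a negative integer.

Let $Y_1$ be the variety of pairs $(x,U)$, where $U\sq k^m$ is a $t$-plane containing the column space of $x\in X$. Define $Y_2$ in the same way using rows. These varieties are vector bundles over Grassmannians. The maps $Y_i\to X$ are projective and birational. They are small, since their exceptional loci have codimensions $n-t+1$ and $m-t+1$. Their largest fibers have dimensions $t(m-t)$ and $t(n-t)$, which are positive and distinct.

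A normal small projective modification of $X$ with relatively ample class $h$ is $\Proj\bigoplus_{j\geq0}R(jh)$. It therefore depends only on the sign of $h\in\Cl(R)\cong\Z$. It follows that relatively ample classes $h_1$ on $Y_1$ and $h_2$ on $Y_2$ are nonzero and have opposite signs.

Let $Y'$ be the normalization of the reduced pullback of $Y_1$ along $\Spec\sigma$. The map $Y'\to Y_1$ is finite and purely inseparable, hence a homeomorphism. So $Y'$ is a small projective modification of $X$ whose largest fiber has dimension $t(m-t)$. The class $\sigma^*h_1$ is relatively ample on $Y'$ and has the sign of $h_2$. Thus $Y'\cong Y_2$ over $X$, a contradiction.
\end{proof}

\begin{remark}
For $t=1$ these rings are invariant rings of a one-dimensional torus. Over $\C$ they behave differently: for all $m,n,t$ as above, $D_{R|\C}$ is a primitive quotient of $U(\mathfrak{sl}_{m+n})$ \cite{LS}. Primitive ideals are stable under the Chevalley anti-automorphism, so $D_{R|\C}\cong D_{R|\C}^{op}$.
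\end{remark}

\section{Smooth varieties and quotient singularities}\label{s-inv}

In this section $k$ is an algebraically closed field of characteristic $p$.

\subsection{Smooth varieties}

Let $X=\Spec R$ and $Y=\Spec S$ be smooth affine varieties of dimension $d\geq1$ over $k$. Let $X_e:=\Spec R^{p^e}$, and let $F_e:X\to X_e$ be the natural map.

A purely inseparable morphism $f:Y\to X_e$ is a finite flat homeomorphism. Hence $f^*f_*$ and $f_*f^*$ are both multiplication by $\deg f$ on Chow groups. We obtain a graded ring isomorphism
$$\tau_f:=F_e^*\circ(f^*)^{-1}:\CH^*(Y)_\Q\longrightarrow\CH^*(X)_\Q.$$
The Pontryagin classes of $X$ are the classes $(-1)^jc_{2j}(T_X\oplus T_X^*)\in\CH^{2j}(X)_\Q$.

\begin{theorem}\label{t-smooth}
Consider the following conditions.
\begin{enumerate}[(1)]
\item The $k$-algebras $D_R$ and $D_S$ are isomorphic.
\item There are $e\geq 0$, a purely inseparable $k$-morphism $f:Y\to X_e$ and a divisible line bundle $L$ on $X_e$ such that $[f_*\mathcal O_Y]=[L\otimes F_{e*}\mathcal O_X]$ in $K_0(X_e)$.
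\item There are $e,f,L$ of the same kind such that $\deg f=p^{de}$, the map $\tau_f$ preserves Pontryagin classes, and $\tau_f(c_1(Y))=c_1(X)+2c_1(F_e^*L)$.
\end{enumerate}
Then (1) and (2) are equivalent, and they imply (3). All three are equivalent if $K_0(X)$ is torsion-free.
\end{theorem}
\begin{proof}
Theorem \ref{t-iso} shows that (1) implies (2). Assume (2) and put $A:=R^{p^e}$. The projective $A$-modules $S$ and $L\otimes_AR$ are stably isomorphic. They remain so over $A^q$, where their rank exceeds $d$ for large $q$. Stably isomorphic projective modules of rank greater than the dimension are isomorphic, by Bass's cancellation theorem \cite[Ch.~IV]{Bass}. Therefore $D_S\cong D_{A^q}(L\otimes_AR)=D_A(L\otimes_AR)$. This algebra is isomorphic to $D_R$ by Proposition \ref{p-fix}.

By Grothendieck--Riemann--Roch \cite[\S15.2]{Ful}, the equality in (2) holds modulo torsion if and only if
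$$f_*\td(Y)=\ch(L)\cdot F_{e*}\td(X).$$
This says that $\deg f=p^{de}$ and $\tau_f(\td Y)=\ch(F_e^*L)\td(X)$. Now
$$\log\td(X)=\frac{c_1(X)}2-\sum_{j\geq1}\frac{B_{2j}}{2j}\ch_{2j}(T_X),$$
and the Bernoulli numbers $B_{2j}$ are nonzero. The classes $\ch_{2j}(T_X)$ and the Pontryagin classes determine each other by universal formulas. So the equality in (2) holds modulo torsion exactly when the conditions in (3) hold. Since $K_0(X_e)\cong K_0(X)$, this proves the remaining assertions.
\end{proof}

\subsection{Quotient singularities}

Let $G$ be a finite group of order prime to $p$. We call a representation $V$ of $G$ over $k$ \emph{free} if $\dim V\geq2$ and no element $g\neq1$ has the eigenvalue $1$. We write $k[[V]]$ for the completed symmetric algebra, $[V]$ for the Brauer character, and $\lambda_V:=\sum_i(-1)^i[\bigwedge^iV]$. Thus $\lambda_V(g)=\prod(1-\zeta)$, where $\zeta$ runs over the complex lifts of the eigenvalues of $g$.

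\begin{lemma}\label{l-koszul}
Let $B=k[[U]]\to k[[W]]=Q$ be a finite, injective, $G$-equivariant $k$-algebra homomorphism, and let $\fn$ be the maximal ideal of $B$. Then $[Q/\fn Q]\cdot\lambda_W=\lambda_U$.
\end{lemma}
\begin{proof}
The module $Q$ is free over $B$. So the Koszul complexes $Q\otimes\bigwedge^\bullet U$ and $Q\otimes\bigwedge^\bullet W$ are equivariant resolutions of $Q/\fn Q$ and of $k$, respectively. Both sides therefore equal $\sum_i(-1)^i[\Tor_i^Q(Q/\fn Q,k)]$.
\end{proof}

We also need Franz's independence lemma \cite{Franz}, \cite[\S12]{Mil}, which is the arithmetic input in the classification of lens spaces. It concerns integers $m_c$, indexed by $c\in(\Z/n)^\times$, with $m_c=m_{-c}$ and $\sum m_c=0$. It states that if $\prod_c(1-\eta^c)^{m_c}=1$ for every complex $n$-th root of unity $\eta\neq1$, then all $m_c$ vanish.

\begin{theorem}\label{t-quot}
Let $V$ and $W$ be free representations of finite groups $G$ and $H$ of order prime to $p$. Put $R=k[[V]]^G$ and $S=k[[W]]^H$. If $D_R\cong D_S$ as $k$-algebras, then there are an isomorphism $G\cong H$ and a one-dimensional character $\chi$ such that
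$$\lambda_V=\chi\lambda_W\qquad\text{and}\qquad V\oplus V^*\cong W\oplus W^*.$$
\end{theorem}
\begin{proof}
Put $P:=k[[V]]$ and $Q:=k[[W]]$. By Theorem \ref{t-iso} there is a purely inseparable $k$-embedding $A:=R^q\to S$ with $S\cong R(E)$ as $A$-modules. In particular $\dim V=\dim W$. We have $A=B^G$, where $B:=P^q=k[[U]]$ and $U$ is the Frobenius twist of $V$. The representation $U$ is again free.

By purity of the branch locus, the punctured spectra of $B$ and $Q$ are simply connected. They are thus the universal \'etale covers of the punctured spectra of $A$ and $S$. Pullback along a purely inseparable map is an equivalence on finite \'etale covers \cite[IX.4.10]{SGA}. We obtain an isomorphism $G\cong H$ and an equivariant $A$-algebra map $B\to Q$ such that $B\otimes_AS\to Q$ is an isomorphism away from the closed point. Likewise, $B\otimes_AR\to P$ is an isomorphism away from the closed point.

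We apply the functor $(B\otimes_A-)^{**}$ to the isomorphism $S\cong R(E)$. The equivariant module $(B\otimes_AA(E))^{**}$ is free of rank one, because $B$ is factorial. By Maschke's theorem it has the form $B\otimes\chi$. Hence $Q\cong P\otimes\chi$ as equivariant $B$-modules, and
$$[Q/\fn Q]=\chi\,[P/\fn P].$$
By Lemma \ref{l-koszul},
\begin{equation}\label{eq-kos}
[Q/\fn Q]\,\lambda_W=\lambda_U=[P/\fn P]\,\lambda_V.
\end{equation}
For $g\neq1$ we have $\lambda_U(g)\neq0$, so $\lambda_V(g)=\chi(g)\lambda_W(g)$. At $g=1$ both sides vanish.

Now let $g$ have order $n>1$, and let $\zeta$ be a primitive complex $n$-th root of unity. By freeness, the lifted eigenvalues of $g$ on $V$ and $W$ are primitive $n$-th roots of unity. Let $m_c$ be the multiplicity of $\zeta^c$ on $V\oplus V^*$ minus its multiplicity on $W\oplus W^*$. For $0<j<n$ we have
$$\prod_c(1-\zeta^{jc})^{m_c}=|\lambda_V(g^j)/\lambda_W(g^j)|^2=1.$$
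By Franz's lemma all $m_c$ vanish. So $V\oplus V^*$ and $W\oplus W^*$ have the same Brauer character, and they are isomorphic.
\end{proof}

Let $n\geq3$ be prime to $p$, let $d\geq2$, and let $a=(a_1,\dots,a_d)$ be a tuple of units modulo $n$. We write $R(n;a)$ for the ring of invariants of $\mu_n$ acting on $k[[x_1,\dots,x_d]]$ with weights $a$. We write $a\sim b$ if, after permuting the $b_i$ and multiplying them by a common unit, we have $b_i=\pm a_i$ with an even number of minus signs. This is the classical condition for the lens spaces $L(n;a)$ and $L(n;b)$ to be diffeomorphic as oriented manifolds \cite[\S12]{Mil}. The function $\lambda_V$, taken up to characters, plays the role of Reidemeister torsion.

\begin{corollary}\label{c-lens}
If $D_{R(n;a)}\cong D_{R(n;b)}$ as $k$-algebras, then $a\sim b$. The converse holds if $-1$ is a power of $p$ modulo $n$.
\end{corollary}
\begin{proof}
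Suppose that the algebras are isomorphic. By Theorem \ref{t-quot} we may assume that $b_i=\delta_ia_i$ with $\delta_i=\pm1$, and that $\lambda_V=\chi\lambda_W$. The identity $1-t^{-1}=-t^{-1}(1-t)$ shows that $\lambda_W$ equals $\delta\lambda_V$ times a one-dimensional character, where $\delta:=\prod\delta_i$. So some character of $\mu_n$ takes the value $\delta$ at every $g\neq1$. Evaluating at a generator and at its square gives $\delta=\delta^2=1$.

Conversely, let $b_i=\delta_ia_i$ with $\delta=1$. Then $\lambda_V=\chi\lambda_W$ for some $\chi$. By hypothesis there are integers $r_i$ with $p^{r_i}\equiv\delta_i$ modulo $n$. Since $\delta=1$, we may arrange that $\sum r_i=0$. Let $q=p^e$ with $e\geq\max|r_i|$. Consider the equivariant embedding
$$B=k[[x_1^q,\dots,x_d^q]]\longrightarrow Q=k[[y_1,\dots,y_d]],\qquad x_i^q\mapsto y_i^{p^{e+r_i}}.$$
Both $Q$ and $P=k[[x_1,\dots,x_d]]$ are free of rank $q^d$ over $B$. The characters $[Q/\fn Q]$ and $\chi[P/\fn P]$ thus agree at $1$, and they agree elsewhere by \eqref{eq-kos}. By Maschke's theorem, an equivariant free $B$-module is determined by its fiber. So $Q\cong P\otimes\chi$.

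Taking invariants gives $R(n;b)\cong R(n;a)(E)$ as modules over $A=B^{\mu_n}$, where $A(E)\cong(B\otimes\chi)^{\mu_n}$. The class of $E$ is killed by $n$, so it is divisible. Now apply Theorem \ref{t-iso}.
\end{proof}

\begin{example}
When $d=2$, the relation $a\sim b$ forces $R(n;a)\cong R(n;b)$. Tame cyclic quotient surface singularities are therefore distinguished from one another by their algebras of differential operators. This is finer information than the perfection: for $p=2$, all the rings $R(5;a_1,a_2)$ are purely inseparable over one another. In dimension three, again for $p=2$, the Gorenstein ring $R(5;1,1,3)$ and the non-Gorenstein ring $R(5;4,4,3)$ have isomorphic algebras of differential operators.
\end{example}

\section{Differential operators over finitely generated rings}\label{s-int}

In Section \ref{s-class} we had no control over the power $q$. In a family over $\Z$ we can take $q=p$ for all large primes, and the purely inseparable ambiguity disappears.

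We reduce modulo large primes and bound degrees, following the strategy of Belov-Kanel and Kontsevich \cite{BK} and Tikaradze \cite{Tik}. They use crystalline differential operators, whose center recovers the cotangent bundle. The new point is Lemma \ref{l-fiber}: with Grothendieck's operators one recovers the variety itself.

\begin{setup}\label{setup-int}
Let $\Lambda\sq\C$ be a finitely generated ring. Let $R=\Lambda[x_1,\dots,x_a]$ and $S=\Lambda[y_1,\dots,y_b]$ be finitely generated $\Lambda$-algebras that become normal domains over $\C$. We write $D=D_{R|\Lambda}$ and $D'=D_{S|\Lambda}$. Let $P$ be an invertible $(D',D)$-bimodule on which the two actions of $\Lambda$ agree.

We fix two descriptions of $P$. In the first, $P=\eps D^{\oplus n}$ consists of columns and $D'=\eps M_n(D)\eps$. In the second, $P=(D')^{\oplus m}\eps'$ consists of rows and $D=\eps'M_m(D')\eps'$. Let $\Sigma\sq P$ consist of the columns of $\eps$ and the rows of $\eps'$. It generates $P$ on either side.
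\end{setup}

By \emph{shrinking} we mean inverting a nonzero element of $\Lambda$. Modules of principal parts are finitely presented, so the formation of $D$ and $D'$ commutes with shrinking. We use $\kappa$ for the residue field at a maximal ideal of $\Lambda$. It is a finite field, whose characteristic we denote by $p$. A subscript $\kappa$ means $-\otimes_\Lambda\kappa$.

After shrinking, $R$ and $S$ are free over $\Lambda$, and all $R_\kappa$ and $S_\kappa$ are normal domains \cite[\S\S6.9, 9.7, 9.9]{EGA}. By shrinking further we can make every $p$ exceed a given bound. Evaluation at $1$ splits the inclusions $R\sq D$ and $S\sq D'$, so $R_\kappa\sq D_\kappa$ and $S_\kappa\sq D'_\kappa$. We do not assume that $D_\kappa$ is the ring of differential operators on $R_\kappa$.

\begin{lemma}\label{l-fiber}
After shrinking, for every $\kappa$ there is a $\kappa$-algebra isomorphism $\sigma_\kappa:R_\kappa\to S_\kappa$ such that $s=\sigma_\kappa(x)$ if and only if
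\begin{equation}\label{eq-rel}
s^pv=vx^p\ \text{ in }P_\kappa\quad\text{for all }v\in\Sigma.
\end{equation}
\end{lemma}
\begin{proof}
Let $d$ be the dimension of $S\otimes_\Lambda\C$. Choose $\theta_1,\dots,\theta_d\in\Der_\Lambda(S)$ and $t_1,\dots,t_d\in S$ with $\det(\theta_i(t_j))\neq0$. After shrinking, every $S_\kappa$ has dimension $d$ and this determinant is nonzero in it. The $\theta_i$ then span the derivations of the fraction field of $S_\kappa$. Since $\kappa$ is perfect and $S_\kappa$ is normal, an element of $S_\kappa$ killed by all the $\theta_i$ is a $p$-th power in $S_\kappa$.

We use the first description of $P$. In it, $\eps$, the $y_j$, the $\theta_i$ and the elements of $\Sigma$ are finitely many matrices over $D$. Shrink so that every $p$ exceeds the orders of all their entries. For such an entry $\xi$ and any $x\in R$ we have
$$[x^p,\xi]\equiv(\ad x)^p(\xi)=0\pmod{pD}.$$
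It follows that $z:=\eps x^p\eps\in D'$ commutes modulo $pD'$ with the $y_j$ and the $\theta_i$. It also follows that $zv\equiv vx^p$ modulo $pP$ for all $v\in\Sigma$.

The operator induced by $z$ on $S/pS$ commutes with $\Lambda$ and with the $y_j$, so it is multiplication by $z(1)$. Thus $z-z(1)$ maps $S$ into $pS$. Since $S$ has no $p$-torsion, $p^{-1}(z-z(1))$ is again a differential operator on $S$. Hence
$$z\equiv z(1)\pmod{pD'}.$$
Commutation with $\theta_i$ now gives $\theta_i(z(1))\in pS$. So the image of $z(1)$ in $S_\kappa$ is a $p$-th power. We have shown that for each $x\in R_\kappa$ some $s\in S_\kappa$ satisfies \eqref{eq-rel}.

This $s$ is unique. Indeed, $\Sigma$ generates $P_\kappa$ on the right, the invertible bimodule $P_\kappa$ is faithful over $D'_\kappa$, and $S_\kappa$ is reduced. The same argument with the second description of $P$ shows, after further shrinking, that each $s$ corresponds to a unique $x$. Finally, the set of pairs $(x,s)$ satisfying \eqref{eq-rel} is a $\kappa$-subalgebra of $R_\kappa\times S_\kappa$. It is therefore the graph of a $\kappa$-algebra isomorphism.
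\end{proof}

\begin{lemma}\label{l-bound}
After shrinking, there is a finitely generated $\Lambda$-submodule $V\sq S$ whose image in every $S_\kappa$ contains $\sigma_\kappa(x_1),\dots,\sigma_\kappa(x_a)$.
\end{lemma}
\begin{proof}
Let $S_{\leq N}$ be the $\Lambda$-span of the monomials of degree at most $N$ in the $y_j$. For each $\xi\in D'$ there is a constant $C$ with $\xi(S_{\leq N})\sq S_{\leq N+C}$ for all $N$. This follows from the identity $\xi(y_jf)=y_j\xi(f)+[\xi,y_j](f)$, by induction on the order of $\xi$ and on $N$.

Let $T$ be the integral closure of the Rees algebra $\bigoplus_NS_{\leq N}t^N$ in $S[t]$. By finiteness of normalization, $T$ is a finitely generated graded $\Lambda$-algebra whose graded pieces are finite $\Lambda$-modules. Its generic fiber is geometrically normal and integral, and $T[t^{-1}]=S[t^{\pm1}]$. After shrinking, every $T_\kappa$ is a normal domain with $T_\kappa[t^{-1}]=S_\kappa[t^{\pm1}]$.

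We use the second description of $P$. Let $\Xi_i\in\eps'M_m(D')\eps'$ be the matrix of $x_i$, and choose one constant $C$ that works for all entries of all the $\Xi_i$. These matrices act on $S^{\oplus m}$. Fix a nonzero $w\in S^{\oplus m}$ with $\eps'w=w$, and let $C'$ bound the degrees of its coordinates. After shrinking, some coordinate $w_0$ of $w$ is nonzero in every $S_\kappa$.

Fix $\kappa$ and $i$, and put $s=\sigma_\kappa(x_i)$. Applying \eqref{eq-rel} to the rows of $\eps'$ gives $\Xi_i^p=s^p\eps'$ in $M_m(D'_\kappa)$. Since $\eps'\Xi_i=\Xi_i$, induction gives $\Xi_i^{pN}=s^{pN}\eps'$ for all $N\geq1$. We apply this to $w$ and find that $s^{pN}w_0$ lies in the image of $S_{\leq CpN+C'}$. In other words,
$$(w_0t^{C'})\,(st^C)^{pN}\in T_\kappa\qquad\text{for all }N\geq1.$$
As $T_\kappa$ is a normal Noetherian domain, this forces $st^C\in T_\kappa$. We may thus define $V$ by $T_C=Vt^C$.
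\end{proof}

\begin{theorem}\label{t-int}
Let $\Lambda\sq\C$ be a finitely generated ring. Let $R$ and $S$ be finitely generated $\Lambda$-algebras such that $R\otimes_\Lambda\C$ and $S\otimes_\Lambda\C$ are normal domains. If $D_{R|\Lambda}$ and $D_{S|\Lambda}$ are Morita equivalent over $\Lambda$, then $R\otimes_\Lambda\C\cong S\otimes_\Lambda\C$ as $\C$-algebras.
\end{theorem}
\begin{proof}
We are in Setup \ref{setup-int}. Take $V\sq S$ as in Lemma \ref{l-bound}. By symmetry, there is a similar submodule $V'\sq R$ for the elements $\sigma_\kappa^{-1}(y_j)$. Fix finite generating sets of $V$ and $V'$.

Consider assignments that send each $x_i$ to a linear combination of the generators of $V$, and each $y_j$ to a linear combination of the generators of $V'$. Since $R$ and $S$ are free over $\Lambda$, the condition that these define mutually inverse algebra homomorphisms is a system of polynomial equations over $\Lambda$ in the coefficients. The system defines a $\Lambda$-scheme $Z$ of finite type.

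By Lemmas \ref{l-fiber} and \ref{l-bound}, the image of $Z$ in $\Spec\Lambda$ contains every closed point. The image is constructible, so it contains the generic point. Hence $Z$ has a $\C$-point over the inclusion $\Lambda\sq\C$, and this point is the required isomorphism.
\end{proof}

\begin{remark}\label{r-fourier}
An isomorphism of complex affine varieties is defined over a finitely generated ring. So two normal complex affine varieties are isomorphic if and only if they have models over some $\Lambda$ whose rings of differential operators are Morita equivalent over $\Lambda$. By contrast, an isomorphism between rings of differential operators over $\C$ need not be defined over any $\Lambda$. For example, the Fourier transform sends the integral operator $\partial^n/n!$ to $\pm x^n/n!$, and so it requires every prime to be invertible.
\end{remark}

\end{document}
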